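\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\disc}{\operatorname{disc}}

\title{On the Erd\H{o}s discrepancy problem in Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Tao proved that every sequence of unit vectors in a Hilbert space has unbounded sums along homogeneous arithmetic progressions. We show that this remains true in every uniformly convex Banach space, and in particular in $L^p$ for $1<p<\infty$. In fact, a sequence of finite discrepancy in such a space tends to zero in multiplicative density. We also show that the statement fails in every space without finite cotype, and hence in some reflexive spaces. The deepest fact about primes that we use is Dirichlet's theorem, so we obtain an elementary solution of the original problem of Erd\H{o}s as well.
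\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \emph{discrepancy} of a sequence $f\colon\N\to X$ in a Banach space $X$ is
\[
\disc(f)=\sup_{m,d\in\N}\|f(d)+f(2d)+\dots+f(md)\|.
\]
Erd\H{o}s \cite{Erdos} asked whether every sequence of signs has infinite discrepancy. The problem was the subject of the Polymath5 project, for which we refer to \cite{Gowers}, and it was solved by Tao \cite{TaoEDP}, who proved the same conclusion for unit vectors in any Hilbert space. Weighted versions were later obtained by Frantzikinakis \cite{Fra}.

Tao's proof starts with a reduction, due to Polymath5, to random completely multiplicative functions. These are handled with the logarithmically averaged two-point Elliott conjecture \cite{TaoElliott}, which in turn rests on the theorem of Matom\"aki and Radziwi\l\l{} \cite{MR}. The reduction is an application of Plancherel's identity, and so it is tied to Hilbert space. Stronger correlation estimates, such as those of \cite{OAI}, do not remove this restriction. This leaves the following question.

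\begin{question}\label{q:main}
Does the discrepancy theorem extend beyond Hilbert space? Specifically, does it hold in every uniformly convex Banach space? Does it hold in every reflexive one?
\end{question}

We know of no earlier positive result for a space that is not isomorphic to a Hilbert space. We show that the answer is yes for uniformly convex spaces and no for reflexive spaces.

\subsection{Results on superreflexive spaces}
A norm is \emph{uniformly convex} if, for sequences $x_n,y_n$ in its unit ball, $\|x_n+y_n\|\to2$ implies $\|x_n-y_n\|\to0$. We call a real or complex Banach space \emph{superreflexive} if it has an equivalent uniformly convex norm. By Enflo's theorem \cite{Enflo}, this agrees with the usual definition. Examples are the spaces $L^p$ and the Schatten classes $S^p$ with $1<p<\infty$.

\begin{theorem}\label{t:main}
Let $X$ be superreflexive. Every $f\colon\N\to X$ with $\inf_n\|f(n)\|>0$ has infinite discrepancy.
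\end{theorem}

This follows from an inequality in which the weights do not depend on the sequence.

\begin{theorem}\label{t:measure}
Let $X$ be superreflexive and $\e>0$. There is a finitely supported probability measure $\nu$ on $\N$ such that every $f\colon\N\to X$ satisfies
\begin{equation}\label{e:main}
\sum_{n}\nu(n)\|f(n)\|\le\e\,\disc(f).
\end{equation}
Consequently, if $\disc(f)<\infty$, then the averages of $\|f(n)\|$ along every multiplicative F{\o}lner sequence tend to zero.
\end{theorem}

A non-principal Dirichlet character shows that the last assertion is false for averages over intervals.

\begin{remark}
An ultrapower of a uniformly convex space is uniformly convex. Hence Theorem~\ref{t:main} has a finite form: for each $C$ there is $N=N(C,X)$ such that any unit vectors $f(1),\dots,f(N)$ have a sum of norm greater than $C$ along some progression $\{d,2d,\dots,md\}\subset[1,N]$.
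\end{remark}

\subsection{Spaces without finite cotype}
Some assumption on the geometry of $X$ is needed.

\begin{theorem}\label{t:cotype}
If $X$ does not have finite cotype, then there is a sequence of unit vectors in $X$ with discrepancy at most $9$.
\end{theorem}

This applies to the reflexive space $(\bigoplus_n\ell_\infty^n)_{\ell_2}$. Together, Theorems~\ref{t:main} and \ref{t:cotype} answer Question~\ref{q:main}.

\subsection{Open questions}
Our results do not decide what happens in a space that has finite cotype but is not superreflexive. The first such case is the following.

\begin{question}
Does every sequence of unit vectors in $L^1$ have infinite discrepancy?
\end{question}

This is the only exponent $0<p\le\infty$ that remains. Indeed, Theorem~\ref{t:cotype} covers $L^\infty[0,1]$. For $0<p<1$, the functions $f(n)(t)=e^{2\pi int}$ have finite discrepancy in the quasi-normed space $L^p[0,1]$, because $|\sin\pi t|^{-p}$ is integrable.

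\subsection{Proof strategy}
We make no reduction to multiplicative functions. Instead we work with the Fej\'er sums
\begin{equation}\label{e:fejer}
W_H(n,d)=\sum_{|h|<H}\Big(1-\frac{|h|}{H}\Big)f(n+hd).
\end{equation}
If $f$ has finite discrepancy, then along any homogeneous progression these sums are small at most positions and most dyadic scales $H$. This is the only use of uniform convexity. It has two consequences that pull in opposite directions.

First, for most dilates $m\mapsto f(Dm)$, the average over each residue class is small (Section~\ref{s:fourier}). Otherwise a Fourier coefficient with denominator $q$ would force one with denominator $q^l$ for every $l$, and hence large Fej\'er sums on a positive proportion of scales. Here we use the Tur\'an--Kubilius inequality as in K\'atai's proof of Daboussi's theorem \cite{Katai}.

Second, on a suitable finite set, $f$ is close to a mixture of such averages (Section~\ref{s:design}). To see this we construct a random homogeneous progression that depends on a fair coin $\sigma_i$ for each position $i$. Turning the coin moves the $i$-th term within its residue class, but barely changes the distribution of any other single term. When we subtract the two conditional expectations of the Fej\'er sum centred at $i$, only the central term survives.

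Our progressions have pairwise distinct differences, which lets us make all of them homogeneous by one translation. This use of the Chinese remainder theorem comes from the work of Ruzsa \cite{Ruzsa} and of Green and Ruzsa \cite[Section 4]{GR} on multiples of primes and the arithmetic Kakeya problem. Averaging over a multiplicative F{\o}lner set already appears in the Polymath5 reduction \cite[Section 2]{TaoEDP}. It is applied to the differences of progressions in \cite{FKM}, and combined with base points chosen by the Chinese remainder theorem in \cite{CMT}.

\subsection{Notational conventions}
We write $\N=\{1,2,\dots\}$, $[K]=\{0,1,\dots,K-1\}$ and $e(t)=e^{2\pi it}$. The letter $p$ denotes a prime from now on, and $p_k$ is the $k$-th prime. The symbol $\E$ denotes an expectation or a uniform average over a finite set. All random variables take finitely many values. Two laws are \emph{$\eta$-close} if their $\ell^1$-distance is at most $\eta$.

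We let $\cD$ be the set of $f\colon\N\to X$ with $\disc(f)\le1$, and we put $f(n)=0$ for $n\le0$. Taking $m=1$ in the definition of discrepancy shows that $\|f(n)\|\le1$ for all $f\in\cD$ and all $n$.

\section{Background material on averages}

\subsection{Multiplicative F{\o}lner sequences}
A sequence of finite sets $\Psi_k\subset\N$ is a \emph{multiplicative F{\o}lner sequence} if $|\Psi_k\cap d\Psi_k|/|\Psi_k|\to1$ for every $d\in\N$. We use the example
\[
\Phi_k=\{p_1^{e_1}\cdots p_k^{e_k}: e_1,\dots,e_k\in[k]\},
\]
which is the set of divisors of $R_k=(p_1\cdots p_k)^{k-1}$.

\subsection{Fej\'er sums in superreflexive spaces}
The next lemma is a form of the quantitative mean ergodic theorem in uniformly convex spaces; compare \cite{AR}.

\begin{lemma}\label{l:fejer}
Let $X$ be superreflexive. There are numbers $\omega(J)$, depending only on $X$ and tending to $0$ as $J\to\infty$, such that
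\[
\E_{j\in[J]}\,\E_{m\in\mathcal I}\,\|W_{2^j}(md,d)\|\le\omega(J)
\]
for all $f\in\cD$, all $d\in\N$ and every finite set $\mathcal I$ of at least $2^{J+1}$ consecutive integers.
\end{lemma}

\begin{proof}
The statement is unaffected by passing to an equivalent norm, so we assume that the norm is uniformly convex. For every $\e>0$ there is then $\kappa>0$ such that all $x,y$ in the unit ball satisfy
\begin{equation}\label{e:convex}
\|x-y\|\le\e+\kappa\Big(\frac{\|x\|^2+\|y\|^2}{2}-\Big\|\frac{x+y}{2}\Big\|^2\Big).
\end{equation}
Indeed, the bracket is at least $(\|x\|-\|y\|)^2/4$. If it tends to $0$ along a sequence of pairs, then $\|x\|$, $\|y\|$ and $\|(x+y)/2\|$ have a common limit along a subsequence, and so $\|x-y\|\to0$ along that subsequence. Thus the bracket is bounded away from $0$ when $\|x-y\|\ge\e$.

The vectors $G(m)=\sum_{l\le m}f(ld)$ and $G_H(m)=\E_{h\in[H]}G(m+h)$ lie in the unit ball, and
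\[
W_H(md,d)=G_H(m)-G_H(m-H),\qquad G_{2H}(m-H)=\frac{G_H(m)+G_H(m-H)}2.
\]
Put $\mathcal E_j=\E_{m\in\mathcal I}\|G_{2^j}(m)\|^2\in[0,1]$. Translating $\mathcal I$ by $H$ changes such an average by at most $H/|\mathcal I|$. Hence \eqref{e:convex} gives
\[
\E_{m\in\mathcal I}\|W_{2^j}(md,d)\|\le\e+\kappa\Big(\mathcal E_j-\mathcal E_{j+1}+\frac{2^{j+1}}{|\mathcal I|}\Big).
\]
The average of the right side over $j\in[J]$ is at most $\e+2\kappa/J$. We let $\omega(J)$ be the infimum of this bound over $\e$.
\end{proof}

\section{A necessary condition for infinite discrepancy}

\begin{proof}[Proof of Theorem~\ref{t:cotype}]
Set $M_0=0$ and $M_1=1$. For $k\ge1$, let $\mathcal P_k$ be a set of $2^{k+2}$ primes larger than $M_k$, and put $M_{k+1}=M_k\max\mathcal P_k$. Let $I_k=(M_{k-1},M_k]\cap\N$. The products $np$ with $n\in I_k$ and $p\in\mathcal P_k$ are distinct and lie in $I_{k+1}$.

By the Maurey--Pisier theorem \cite{MP}, a space without finite cotype contains a $2$-isomorphic copy of $\ell_\infty^n$ for every $n$. So there are vectors $v_n\in X$ such that, for every $k$ and all scalars $\beta_n$,
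\[
\max_{n\in I_k}|\beta_n|\le\Big\|\sum_{n\in I_k}\beta_nv_n\Big\|\le2\max_{n\in I_k}|\beta_n|.
\]
We define $f$ and numbers $t_m\in[0,2]$ recursively by
\[
f(m)=\begin{cases}
t_mv_m-2^{-k-2}t_nv_n&\text{if $m=np$ with $n\in I_k$, $p\in\mathcal P_k$},\\
t_mv_m&\text{otherwise}.
\end{cases}
\]
The subtracted vector has norm at most $1/2$, so by continuity we can choose $t_m$ with $\|f(m)\|=1$.

For $P=\{d,2d,\dots,ld\}$ we have
\[
\sum_{m\in P}f(m)=\sum_{k\ge1}\sum_{n\in I_k}\beta_nt_nv_n,\qquad
\beta_n=1_P(n)-\E_{p\in\mathcal P_k}1_P(np)\in[-1,1].
\]
If $M_{k-1}\ge ld$, then $\beta_n=0$ on $I_k$. Suppose that $M_{k+1}\le ld$ and $n\in I_k$. If $d\mid n$, then $\beta_n=0$. If $d\nmid n$, then $d\mid np$ for at most one prime $p$, so $|\beta_n|\le2^{-k-2}$. At most two values of $k$ satisfy $M_{k-1}<ld<M_{k+1}$. The sum therefore has norm at most $2\cdot4+4\sum_{k\ge1}2^{-k-2}=9$.
\end{proof}

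\section{Fourier coefficients of dilates}\label{s:fourier}

From now on $X$ is superreflexive. We may also assume that it is complex, since the complexification of a real space $X$ is isomorphic to $X\oplus X$, and so is again superreflexive.

For $f\in\cD$, an interval $I=(x,x+\Lambda]$, $D\in\N$ and real $\theta$, put
\[
c_I(D,\theta)=\frac D\Lambda\sum_{m:\,Dm\in I}f(Dm)e(m\theta).
\]

\begin{proposition}\label{p:fourier}
For every rational $\theta$ we have $\E_{D\in\Phi_k}\|c_I(D,\theta)\|\to0$ as $k\to\infty$, uniformly over $f\in\cD$ and over intervals $I$ of length $\Lambda\ge kR_k$.
\end{proposition}

\begin{proof}
Write $c=c_I$ and $\gamma(\theta)=\E_{D\in\Phi_k}\|c(D,\theta)\|$. In this proof $o(1)$ denotes a quantity that tends to $0$ as $k\to\infty$, uniformly in $f$, $I$ and $D\in\Phi_k$, with all other parameters fixed. For $D\in\Phi_k$, the integers $m$ with $Dm\in I$ form an interval of $\Lambda/D+O(1)$ integers, and there are at least $k$ of them.

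For fixed $d\in\N$ we have $\|c(Dd,\theta)\|\le1+d/k$, so the F{\o}lner property gives
\begin{equation}\label{e:folner}
\E_{D\in\Phi_k}\|c(Dd,\theta)\|=\gamma(\theta)+o(1).
\end{equation}
If $\theta\in\Z$, then $\gamma(\theta)\le2/k$ because $\disc(f)\le1$. It remains to treat denominators $q\ge2$.

\medskip
\underline{Step 1}: \emph{If $\theta,\theta'$ are reduced fractions with the same denominator, then $\gamma(\theta)=\gamma(\theta')+o(1)$.}

By Dirichlet's theorem, there are finite sets $\mathcal P$ of primes satisfying $p\theta\equiv\theta'\pmod 1$ for which $\lambda=\sum_{p\in\mathcal P}1/p$ is arbitrarily large. Fix one. Expanding the square gives
\[
\frac D\Lambda\sum_{m:\,Dm\in I}\Big(1-\frac1\lambda\sum_{p\in\mathcal P}1_{p\mid m}\Big)^2\le\frac1\lambda+o(1).
\]
By the Cauchy--Schwarz inequality and the bound $\|f(n)\|\le1$, it follows that
\[
\Big\|c(D,\theta)-\frac1\lambda\sum_{p\in\mathcal P}\frac1p\,c(Dp,\theta')\Big\|\le\lambda^{-1/2}+o(1).
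\]
Averaging over $D$ and using \eqref{e:folner}, we get $\gamma(\theta)\le\gamma(\theta')+\lambda^{-1/2}+o(1)$. The claim follows, since $\lambda$ can be arbitrarily large and the roles of $\theta,\theta'$ are symmetric.

\medskip
\underline{Step 2}: \emph{For $l\in\N$ we have $q\gamma(1/q)\le q^l\gamma(1/q^l)+o(1)$.}

Let $d=q^{l-1}$. Detecting the condition $d\mid m$ with additive characters gives the identity
\[
c(Dd,1/q)=\sum_{b\in[d]}c\Big(D,\frac{1+bq}{q^l}\Big).
\]
All the fractions on the right are reduced. We take norms, average over $D$, and apply \eqref{e:folner} and Step~1.

\medskip
\underline{Step 3}: \emph{Comparison with Fej\'er sums.}

Put $w_j=\E_{D\in\Phi_k}\E_{m:\,Dm\in I}\|W_{2^j}(mD,D)\|$. Shifting the variable of summation gives
\[
\frac D\Lambda\sum_{m:\,Dm\in I}W_H(mD,D)e(m\theta)=\frac{\sin^2(\pi H\theta)}{H\sin^2(\pi\theta)}\,c(D,\theta)+O(H^2/k).
\]
Take $\theta=q^{-l}$, and let $H=2^{j_l}$ be the largest power of two not exceeding $q^l/2$. The scalar factor on the right is then at least $4H/\pi^2\ge q^l/\pi^2$. With Step~2, this yields
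\[
q\gamma(1/q)\le\pi^2w_{j_l}+o(1).
\]
The exponents $j_1,\dots,j_{l_0}$ are distinct elements of $[ql_0]$. Summing over $l\le l_0$ and applying Lemma~\ref{l:fejer} with $J=ql_0$, we obtain
\[
\gamma(1/q)\le\pi^2\omega(ql_0)+o(1).
\]
Since $l_0$ is arbitrary, $\gamma(1/q)=o(1)$. Step~1 extends this to all reduced fractions with denominator $q$.
\end{proof}

We need the proposition in the following form. Let $\Phi$ be a nonempty set of divisors of $R\in\N$, let $L,S\in R\N$ and let $q\in\N$. Define
\[
\Gamma(f;q,\Phi,R,L,S)=\sup_{N\in R\Z}\ \E_{D\in\Phi}\ \E_{s\in[S],\,D\mid s}\ \big\|\E_{1\le r\le L/D}\,f(N+s+qDr)\big\|.
\]

\begin{corollary}\label{c:classes}
For each $q\in\N$ we have $\Gamma(f;q,\Phi_k,R_k,kR_k,S)\to0$ as $k\to\infty$, uniformly over $f\in\cD$ and $S\in R_k\N$.
\end{corollary}

\begin{proof}
Put $L=kR_k$, fix $N\in R_k\Z$, and let $I(s')=(N+s',N+s'+qL]$. Suppose that $D\in\Phi_k$, $D\mid s$ and $s\le s'<s+D$. The numbers $N+s+qDr$ with $1\le r\le L/D$ are exactly the elements of $I(s')$ that are congruent to $N+s$ modulo $qD$. With $m_0=(N+s)/D$ we therefore have
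\[
\E_{1\le r\le L/D}\,f(N+s+qDr)=\sum_{a\in[q]}e(-am_0/q)\,c_{I(s')}(D,a/q).
\]
So the average in the definition of $\Gamma$ is at most
\[
\sum_{a\in[q]}\E_{s'\in[S]}\,\E_{D\in\Phi_k}\|c_{I(s')}(D,a/q)\|,
\]
and Proposition~\ref{p:fourier} applies.
\end{proof}

\section{A random homogeneous progression}\label{s:design}

In this section we bound the values of $f$ by its averages over residue classes. It is essential that the moduli are fixed before $\Phi$, $R$ and $L$.

\begin{proposition}\label{p:design}
For every $\e>0$ there is a finite set $\mathcal Q\subset\N$ with the following property. Let $\Phi$ be a nonempty set of divisors of $R\in\N$, and let $L\in R\N$. Then there are $S\in R\N$ and a finitely supported probability measure $\nu$ on $\N$ such that every $f\in\cD$ satisfies
\[
\sum_n\nu(n)\|f(n)\|\le6\e+\max_{q\in\mathcal Q}\Gamma(f;q,\Phi,R,L,S).
\]
\end{proposition}

\subsection{Hiding a coin in a line}
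We begin with a random line $h\mapsto x+hy$. Its slope records the toss of a coin, while its value at any one point with $0<|h|\le K$ reveals almost nothing about the toss.

\begin{lemma}\label{l:coin}
Let $K\in\N$ and $\eta>0$. There are $Y\in\N$ and a random triple $(\sigma,x,y)\in\{0,1\}\times\Z\times[Y]$ such that:
\begin{enumerate}
\item $\sigma$ is uniformly distributed, and $x=0$ whenever $\sigma=0$;
\item $y$ determines $\sigma$ and $x$;
\item for $0<|h|\le K$, the laws of $x+hy$ given $\sigma=0$ and given $\sigma=1$ are $\eta$-close.
\end{enumerate}
\end{lemma}

\begin{proof}
We first construct $x$ and $y$ in $\Z^n$, where $n\ge2K/\eta^2$. The set $Z=\{K!/h:0<|h|\le K\}$ consists of $2K$ nonzero integers. Choose $\sigma\in\{0,1\}$, $z\in Z^n$ and a coordinate $c$ uniformly and independently. With $\mathbf e_c$ the $c$-th basis vector, put
\[
(x,y)=\begin{cases}(0,\ z)&\text{if }\sigma=0,\\
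(K!\,\mathbf e_c,\ z-z_c\mathbf e_c)&\text{if }\sigma=1.\end{cases}
\]
The vector $y$ has no zero entry if $\sigma=0$, and it has a single zero entry, in position $c$, if $\sigma=1$. Thus (1) and (2) hold.

Let $0<|h|\le K$. If $\sigma=0$, then $x+hy=hz$. If $\sigma=1$, then $x+hy=hz'$, where $z'$ is $z$ with its $c$-th entry replaced by $K!/h$. The density of $z'$ with respect to the uniform measure on $Z^n$ is
\[
w\longmapsto\frac{2K}{n}\,\#\{c:w_c=K!/h\}.
\]
This function has mean $1$ and variance at most $2K/n\le\eta^2$, which gives (3).

Finally, apply to $x$ and $y$ a homomorphism $\Z^n\to\Z$ that is injective on the possible values of $y$, and add a constant to $y$ to make it nonnegative. Both operations preserve (1)--(3).
\end{proof}

\subsection{The proof of Proposition~\ref{p:design}}

\subsubsection{Choosing the parameters}
Choose $J$ with $\omega(J)\le\e$, and put $K=2^{J+1}$ and $\eta=\e/K$. Let $Y$ and $(\sigma,x,y)$ be given by Lemma~\ref{l:coin}. Choose an integer $A\ge2K!/\eta$, and set
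\[
Q=(A^K)!,\qquad q_i=K!\,A^iQ,\qquad\mathcal Q=\{q_i:i\in[K]\}.
\]
These choices depend only on $\e$ and $X$.

Now let $\Phi,R,L$ be given, and put $T=R+|\Phi|LA^K$. For each $1\le r\le L$ choose $u_r\in\N$ such that
\begin{equation}\label{e:u}
\gcd(u_r+rQb,\ T!)=1\qquad\text{for all }b\in[A^K].
\end{equation}
This is possible by the Chinese remainder theorem. A prime $p\le A^K$ divides $Q$, so we may take $u_r\equiv1\pmod p$. For a larger prime $p$ there are at most $A^K<p$ residue classes to avoid.

For $D\in\Phi$, $1\le r\le L$, $a_j\in[A]$ and $\sigma_j\in\{0,1\}$, consider the affine function
\begin{equation}\label{e:phi}
\phi(t)=D\Big(tu_r+rQ\sum_{j\in[K]}A^j\big((t-j)a_j+K!\,\sigma_j\big)\Big).
\end{equation}
Let $C$ be an upper bound for $|\phi(t)|$ over $t\in[K]$ and all these parameters. Choose $S\in R\N$ with $S\ge2C/\e$.

Let $\mu$ be the law of the following triple $(D,r,s)$. First $D$ is chosen uniformly from $\Phi$. Then $r\in\{1,\dots,L/D\}$ and $s\in[S]\cap D\Z$ are chosen uniformly and independently. Since $\mu$ has rational weights, it is the image of the uniform measure on $\Z/M\Z$ under some map $\tau$, for a suitable $M\in\N$.

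\subsubsection{Constructing the progression}
For each $j\in[K]$, let $\alpha_j$ be uniform on $[M]$, let $a_j$ be uniform on $[A]$, and let $(\sigma_j,x_j,y_j)$ be a copy of $(\sigma,x,y)$. We take these $3K$ random objects to be independent. An \emph{outcome} is a joint value that they attain with positive probability, and $V$ denotes the number of outcomes. Put
\[
(D,r,s)=\tau(\alpha_0+\dots+\alpha_{K-1}\bmod M).
\]
Define $\phi$ by \eqref{e:phi}, and let
\begin{align*}
\psi(t)&=\sum_{j\in[K]}(MY)^j\big(x_j+(t-j)(y_j+Y\alpha_j)\big),\\
\ell(t)&=\xi+t\delta_0+B\psi(t)+s+\phi(t).
\end{align*}
Here $B,\delta_0,\xi$ are non-random positive integers. We now choose them, in this order, so that the slope $\delta$ of $\ell$ divides $\ell(0)$ for every outcome.

We have $\delta=\delta_0+B\psi'+\phi'$, where
\[
\psi'=\sum_j(MY)^j(y_j+Y\alpha_j),\qquad\phi'=D(u_r+rQb),\qquad b=\sum_jA^ja_j\in[A^K].
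\]
Let $B$ be a multiple of $R\cdot T!\cdot V!$ that exceeds every value of $\phi'$. Then $B\psi'+\phi'$ determines $\psi'$ and $\phi'$. The digits of $\psi'$ determine all the $\alpha_j$ and $y_j$, and hence $(D,r,s)$ and all the $\sigma_j,x_j$. After that, $\phi'$ determines $b$ and so all the $a_j$. Thus the $V$ outcomes give $V$ distinct numbers $B\psi'+\phi'$.

Let $p>T$ be one of the finitely many primes that divide a difference of two of these numbers. The numbers occupy fewer than $p$ residue classes modulo $p$. This is clear if $p>V$. If $p\le V$, then $p\mid B$, while $\phi'$ takes at most $|\Phi|LA^K<p$ values. Since $p\nmid R\cdot T!$, we can choose $\delta_0$ to be a positive multiple of $R\cdot T!$ such that no such prime divides any value of $\delta$.

For every outcome, $\delta/D$ is an integer congruent to $u_r+rQb$ modulo $T!$. By \eqref{e:u}, all its prime factors exceed $T$, and in particular it is coprime to $R$. A prime that divides $\delta/D$ for two different outcomes would divide the difference of the two slopes, which our choice of $\delta_0$ excludes. So the $V$ integers $\delta/D$ are pairwise coprime.

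By the Chinese remainder theorem, there are arbitrarily large $\xi\in R\N$ such that $\delta/D$ divides $\ell(0)$ for every outcome. Each term of $\ell(0)$ is also a multiple of $D$, which is coprime to $\delta/D$. Hence $\delta\mid\ell(0)$. We fix such a $\xi$, large enough that the numbers
\[
N_i=\xi+i\delta_0+B\sum_{j\ne i}(MY)^j\big(x_j+(i-j)(y_j+Y\alpha_j)\big),\qquad i\in[K],
\]
are always positive. Note that $R\mid N_i$.

For every outcome, $\ell(0),\dots,\ell(K-1)$ are consecutive multiples of $\delta$. Therefore Lemma~\ref{l:fejer} gives, for every $f\in\cD$ and every outcome,
\begin{equation}\label{e:small}
\E_{H\in\{1,2,4,\dots,2^{J-1}\}}\,\E_{i\in[K]}\,\|W_H(\ell(i),\delta)\|\le\e.
\end{equation}

\subsubsection{Isolating the central term}
Fix $f\in\cD$, $i\in[K]$ and $H\le K$. Let $\mathcal F_i$ consist of all the $\alpha_j$, together with $a_j,\sigma_j,x_j,y_j$ for $j\ne i$. These variables determine $(D,r,s)$, and
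\begin{equation}\label{e:split}
\ell(i+h)=n_{i,h}+B(MY)^i(x_i+hy_i)+DrQA^i(ha_i+K!\,\sigma_i),
\end{equation}
where $n_{i,h}$ is determined by $\mathcal F_i$. Write $\E^0$ and $\E^1$ for the conditional expectations given $\mathcal F_i$ and given $\sigma_i=0$ or $\sigma_i=1$, respectively.

Suppose that $0<|h|<H$. By Lemma~\ref{l:coin}, the two conditional laws of $x_i+hy_i$ are $\eta$-close. The same is true of $ha_i+K!\,\sigma_i$, since $ha_i+K!=h(a_i+K!/h)$ and $2K!/A\le\eta$. These two quantities are conditionally independent. Hence \eqref{e:split} gives
\[
\|\E^0f(\ell(i+h))-\E^1f(\ell(i+h))\|\le2\eta.
\]
The terms with $h\ne0$ in \eqref{e:fejer} have total weight $H-1\le K$. Applying $\E^0-\E^1$ to $W_H(\ell(i),\delta)$, we deduce that
\begin{equation}\label{e:central}
\|\E^0f(\ell(i))-\E^1f(\ell(i))\|\le2\e+\E^0\|W_H(\ell(i),\delta)\|+\E^1\|W_H(\ell(i),\delta)\|.
\end{equation}

Let $\E_x$ denote the average over the law of $x$ given $\sigma=1$ in Lemma~\ref{l:coin}. By \eqref{e:split} with $h=0$,
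\[
\E^0f(\ell(i))=f(n_{i,0}),\qquad\E^1f(\ell(i))=\E_xf\big(n_{i,0}+B(MY)^ix+q_iDr\big).
\]
The coin $\sigma_i$ is fair and independent of $\mathcal F_i$, so the last two terms of \eqref{e:central} have total expectation $2\,\E\|W_H(\ell(i),\delta)\|$. We take expectations, average over $i$ and $H$, and use \eqref{e:small}. This gives
\begin{equation}\label{e:twin}
\E_{i\in[K]}\,\E\,\big\|f(n_{i,0})-\E_xf\big(n_{i,0}+B(MY)^ix+q_iDr\big)\big\|\le4\e.
\end{equation}

\subsubsection{Averaging over the residue class}
We have $n_{i,0}=N_i+s+\phi_i$, where $\phi_i$ is the value of $\phi(i)$ with $\sigma_i$ replaced by $0$. Condition on all the variables with index $j\ne i$. This fixes $N_i$. The variable $\alpha_i$ is still uniform, so $(D,r,s)$ still has law $\mu$. Conditioning further on $D$ and $r$ fixes $\phi_i$, which is a multiple of $D$ with $|\phi_i|\le C$. The conditional laws of $s$ and $s+\phi_i$ are therefore $(2C/S)$-close, and $2C/S\le\e$.

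The norm in \eqref{e:twin} is at most $2$, so we may remove $\phi_i$ at a cost of at most $2\e$. We obtain
\[
\E_{i\in[K]}\,\E_{N_i}\,\E_{(D,r,s)\sim\mu}\,\big\|f(N_i+s)-\E_xf\big(N_i+B(MY)^ix+s+q_iDr\big)\big\|\le6\e,
\]
where $(D,r,s)$ is independent of $N_i$. The first term does not depend on $r$. Moving the average over $r$ inside the norm and using the triangle inequality, we find that
\begin{multline*}
\E_{i\in[K]}\,\E_{N_i}\,\E_{D,s}\,\|f(N_i+s)\|\\
\le6\e+\E_{i\in[K]}\,\E_{N_i}\,\E_x\,\E_{D,s}\,\big\|\E_{1\le r\le L/D}\,f\big(N_i+B(MY)^ix+s+q_iDr\big)\big\|.
\end{multline*}
Since $N_i+B(MY)^ix\in R\Z$, the last term is at most $\max_{q\in\mathcal Q}\Gamma(f;q,\Phi,R,L,S)$. We take $\nu$ to be the law of $N_i+s$, with $i$ uniform on $[K]$. It does not depend on $f$, and Proposition~\ref{p:design} is proved.\qed

\section{Concluding the proofs of Theorems~\ref{t:main} and \ref{t:measure}}

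\begin{proof}[Proof of Theorem~\ref{t:measure}]
Let $\mathcal Q$ be the finite set given by Proposition~\ref{p:design} with $\e/7$ in place of $\e$. By Corollary~\ref{c:classes}, we can choose $k$ so large that
\[
\Gamma(f;q,\Phi_k,R_k,kR_k,S)\le\e/7
\]
for all $q\in\mathcal Q$, $f\in\cD$ and $S\in R_k\N$. Applied with $\Phi=\Phi_k$, $R=R_k$ and $L=kR_k$, Proposition~\ref{p:design} gives a measure $\nu$ with $\sum_n\nu(n)\|f(n)\|\le\e$ for all $f\in\cD$. Rescaling $f$ gives \eqref{e:main}.

Now suppose that $\disc(f)<\infty$, and let $(\Psi_j)$ be a multiplicative F{\o}lner sequence. Each dilate $n\mapsto f(an)$ has discrepancy at most $\disc(f)$, so
\[
\sum_n\nu(n)\,\E_{a\in\Psi_j}\|f(an)\|\le\e\,\disc(f).
\]
Since $f$ is bounded, for each fixed $n$ the inner average differs from $\E_{a\in\Psi_j}\|f(a)\|$ by a quantity that tends to $0$. Hence $\limsup_j\E_{a\in\Psi_j}\|f(a)\|\le\e\,\disc(f)$ for every $\e>0$.
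\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By \eqref{e:main}, we have $\disc(f)\ge\e^{-1}\inf_n\|f(n)\|$ for every $\e>0$.
\end{proof}

\end{document}
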